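\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ee}{\varepsilon}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\CB}{\operatorname{CB}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}

\begin{document}

\title[Birational automorphisms of conic bundles]{Birational automorphisms of conic bundles in arbitrary characteristic}
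\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the birational automorphism group of a conic bundle of dimension at least three is acylindrically hyperbolic if and only if the conic bundle structure is not unique. This group always surjects onto a free product with one infinite factor for each class of conic bundle structures. The base and the characteristic are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $k$ is an algebraically closed field of any characteristic.

A variety may be birational to many Mori fiber spaces. Over the complex numbers, any two of them are joined by finitely many Sarkisov links. This was proved for threefolds in \cite{Cor95}, in every dimension in \cite{HM13}, and for generalized pairs in \cite{Liu18}. The theory began with conic bundles: Sarkisov showed that a standard conic bundle over $S$ with discriminant $\Delta$ has no second conic bundle structure when $|4K_S+\Delta|\neq\emptyset$ (\cite{Sar80}, \cite{Sar82}).

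When the structure is unique, every birational automorphism preserves it. The group $\Bir(X)$ is then built from the automorphisms of a conic and the birational automorphisms of the base. When the structure is not unique, the links are too numerous to list, and $\Bir(X)$ is far less accessible.

\begin{ques}\label{ques}
Let $X$ be a conic bundle. What are the quotients of $\Bir(X)$? Which property of this group distinguishes the case of a unique conic bundle structure from the other case?
\end{ques}

The closest earlier result is due to Blanc, Lamy and Zimmermann.

\begin{thm}[{\cite[Theorem B]{BLZ21}}]\label{thm: blz}
Let $X$ be a complex variety of dimension at least $3$ which is birational to a conic bundle. Then $\Bir(X)$ surjects onto an infinite direct sum of copies of $\Zz/2$.
\end{thm}

They also construct a homomorphism to a free product indexed by the classes of conic bundles \cite[Theorem D]{BLZ21}. Their proof uses the minimal model program, the relations between Sarkisov links, and the boundedness of Fano varieties.

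Hyperbolicity has mostly been studied for rational varieties. The plane Cremona group is acylindrically hyperbolic by \cite{CL13} and \cite{Lon16}, and $\Bir(\Pp^3_{\mathbb C})$ is a free product by \cite{Zik23}. Further quotients of birational automorphism groups are found in \cite{LZ20}, \cite{LS24} and \cite{BSY22}.

A \emph{conic structure} on $X$ is a subfield $k\subset F\subset k(X)$ such that $k(X)$ is the function field of a smooth conic over $F$. We write $\CB(X)$ for the set of $\Bir(X)$-orbits of conic structures, and we put $A:=\bigoplus_{\Nn}\Zz/2$. Our main theorem addresses Question \ref{ques} for all conic bundles at once.

\begin{thm}\label{thm: main}
Assume that
\begin{itemize}
\item $X$ is a variety over $k$ of dimension $n\geq 3$, and
\item $X$ has at least one conic structure.
\end{itemize}
Then
\begin{enumerate}
\item there is a surjective homomorphism
$$\Bir(X)\longrightarrow\mathop{\ast}_{\CB(X)}A$$
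onto the free product of copies of $A$ indexed by $\CB(X)$, and
\item $\Bir(X)$ is acylindrically hyperbolic if and only if $X$ has more than one conic structure.
\end{enumerate}
\end{thm}

In (2) the structures are counted as subfields, so two of them may lie in the same orbit. Both parts come from the following statement.

\begin{thm}\label{thm: tree}
Let $X$ be a variety over $k$ of dimension $n\geq 3$ with more than one conic structure. Then $\Bir(X)$ acts on a simplicial tree $\Tt$ such that
\begin{enumerate}
\item one of the two classes of the bipartition of $\Tt$ is the set of all conic structures on $X$, with its natural action, and
\item some element acts hyperbolically, and its axis contains a segment of length $4$ whose pointwise stabilizer is finite.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor: main}
Let $X$ be as in Theorem \ref{thm: tree}. Then every countable group embeds in a quotient of $\Bir(X)$, and no infinite subnormal subgroup of $\Bir(X)$ is simple.
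\end{cor}

For instance, the corollary applies to $B\times\Pp^2$ for any variety $B$ of positive dimension. It also applies to every smooth cubic hypersurface of dimension at least $3$ in characteristic different from $2$, by projection from two general lines.

Theorem \ref{thm: main} goes beyond Theorem \ref{thm: blz} in three ways. First, part (2) expresses uniqueness in Sarkisov's sense as a property of an abstract group; to our knowledge this equivalence is new even over $\mathbb C$. Second, the homomorphism in (1) is onto the whole free product. Third, the characteristic is arbitrary, and the bases of the conic bundles need not have smooth projective models. The emphasis throughout is on arbitrary $X$ rather than on projective space. We do not factor birational maps into Sarkisov links in positive characteristic, and we prove nothing about Mori fiber spaces with fibers of higher dimension.

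The proof uses neither the minimal model program nor resolution of singularities. From \cite{HM13} and from the program with double scaling of \cite{Liu18} we borrow the idea of moving along a segment of polarizations. We then follow the conic structure of least degree along the segment. The main step is a Noether--Fano inequality (Theorem \ref{thm: nf}) of the kind found by Sarkisov, with his constant $4$. Its local part is related to Corti's inequality for mobile systems on surfaces \cite{Cor00}. We express it through the valuation of a resultant, a function on the tree of $\PGL_2$ which is familiar in arithmetic dynamics \cite{Rum15}. The idea of counting elementary transformations along complicated divisors modulo $2$ is taken from \cite{BLZ21}, and the passage from trees to acylindrical hyperbolicity follows \cite{MO15}.

\section{Notation and conventions}
We fix $X$ of dimension $n\geq 3$, put $K:=k(X)$, and identify $\Bir(X)$ with $G:=\Aut(K/k)$.

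\begin{defn}[Valuations and forms]
Let $M/k$ be a function field of transcendence degree $m$. A \emph{divisorial valuation} $w:M^\times\to\Zz$ is the order of vanishing along a prime divisor on a normal model of $M$. Its ring is denoted by $\Oo_w$. Since $k$ is perfect, $\Omega^m_{\Oo_w/k}$ is free of rank one. This defines $\ord_w\eta$ for any nonzero $\eta\in(\Omega^m_{M/k})^{\otimes N}$, where $N\geq 1$.

By Abhyankar's inequality, the restriction of $w$ to a subfield $k\subset M'\subset M$ is either trivial or equal to $rE$, where $r$ is a positive integer and $E$ is divisorial. If $M/M'$ is finite and separable, then regular forms pull back to regular forms, so that
\begin{equation}\label{eq: pullback}
\ord_w\eta\geq r\ord_E\eta\qquad\text{for }\eta\in(\Omega^m_{M'/k})^{\otimes N}.
\end{equation}
\end{defn}

\begin{defn}[Degrees]
Let $F$ be a conic structure, with conic $Q_F$ and stabilizer $J_F\subset G$. The field $F$ is algebraically closed in $K$, so no conic structure contains another one. A \emph{place} of $K/F$ is the valuation $w$ of a closed point of $Q_F$. It is divisorial, and $\deg w$ denotes the degree of the point. For $h\in K^\times$ we put
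$$d_F(h):=\sum_w\deg w\cdot\max\{0,-w(h)\},$$
where $w$ runs over the places of $K/F$. This integer is zero exactly when $h\in F$.

Since $Q_F$ is smooth, $\Omega^n_{\Oo_w/k}=\Omega^{n-1}_{F/k}\otimes_F\Omega_{\Oo_w/F}$ for every place $w$. Hence
\begin{equation}\label{eq: degree}
\sum_w\deg w\cdot\ord_w\Theta=-2N\qquad\text{for }0\neq\Theta\in(\Omega^n_{K/k})^{\otimes N}.
\end{equation}
\end{defn}

\begin{defn}[Vertices]
Let $F$ be a conic structure and $E$ a divisorial valuation of $F$, with completion $\widehat F$ and uniformizer $\pi$. We say that $E$ is \emph{split} if $Q_F$ has a point over a subfield $L\subset\widehat F$ which is separable of degree at most $2$ over $F$.

In this case $(Q_F)_{\widehat F}\cong\Pp^1$. Each coordinate $t$ on this line defines a Gauss valuation $\sum a_it^i\mapsto\min_iE(a_i)$. The restrictions of these valuations to $K$ are called the \emph{vertices over $E$}. By density, a Gauss valuation is determined by its restriction to $K$, and $t$ may be chosen over $L$. The vertices over $E$ are the vertices of the Bruhat--Tits tree of $\PGL_2(\widehat F)$. In this tree, $t$ and $(t-a)/\pi^l$ define vertices at distance $l$ whenever $E(a)\geq 0$ and $l\geq 0$.
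\end{defn}

\begin{defn}[Polarizations]
A \emph{polarization} is a finite formal sum $H=\sum\lambda_i[h_i]$, where the $\lambda_i$ are positive real numbers and the $h_i\in K^\times$ generate $K$ over $k$. The polarizations form a convex set on which $G$ acts. Any function on $K^\times$, such as $d_F$, extends linearly to polarizations. Note that $d_F(H)>0$ for every $F$. We put
$$U_F:=\{H\mid d_F(H)<d_{F'}(H)\text{ for every conic structure }F'\neq F\}.$$
\end{defn}

\begin{defn}
Let a group act by isometries on a Gromov hyperbolic space. A loxodromic element $g$ is called \emph{WPD} if, for some (equivalently, any) point $x$ and every $R>0$, there is an integer $M>0$ such that only finitely many elements move both $x$ and $g^Mx$ by at most $R$. A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and has an action with a loxodromic WPD element. See \cite[Theorem 1.2]{Osi16} for equivalent definitions.
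\end{defn}

\section{Preliminaries}
We first recall the classical formulas for infinitely near points. See \cite[Lemma 2.45]{KM98} for Zariski's finiteness lemma, and \cite[Chapter 14]{HS06} for dimension two.

\begin{lem}\label{lem: blowups}
Let $R_1$ be a regular local ring of dimension at least $2$, essentially of finite type over $k$, and let $w$ be a divisorial valuation dominating $R_1$. Successive blow-ups of the center of $w$ give regular local rings
$$(R_1,\mm_1)\subset\dots\subset(R_l,\mm_l)\subset R_{l+1}=\Oo_w,\qquad\dim R_i\geq 2\text{ for }i\leq l.$$
The integers $p_i:=w(\mm_i)$ satisfy $p_1\geq\dots\geq p_l=1$. For a nonzero ideal $\bb=\bb_1\subset R_1$, let $m_i$ be the $\mm_i$-adic order of $\bb_i$, where $\bb_iR_{i+1}=\mm_i^{m_i}\bb_{i+1}$. Then
\begin{enumerate}
\item a generator of the top exterior power of $\Omega_{R_1/k}$ has order $\sum p_i(\dim R_i-1)$ along $w$,
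\item $w(\bb)=\sum p_im_i$, and if $\bb$ is principal then $m_1\geq\dots\geq m_l$, and
\item if $\dim R_1=2$ and $\bb=(f,g)$ has finite colength, then
$$\operatorname{length}(R_1/\bb)\geq\sum_i[R_i/\mm_i:R_1/\mm_1]\,m_i^2.$$
\end{enumerate}
\end{lem}

\begin{lem}\label{lem: regions}
The sets $U_F$ are nonempty, convex and pairwise disjoint. A segment of polarizations meets only finitely many of them, and it meets each of them in a relatively open interval.
\end{lem}

\begin{proof}
Convexity and disjointness are clear. Let $x_1,\dots,x_{n-1}$ be a transcendence basis of $F$. If $F'\neq F$, then some $x_i$ is not in $F'$. Thus $H+M\sum[x_i]\in U_F$ for every polarization $H$ and every $M>d_F(H)$.

Let $h_1,\dots,h_s$ be the functions which occur in the given segment, and put $v(F):=(d_F(h_i))_i\in\Zz_{\geq0}^s$. If $U_F$ meets the segment, then there is no $F'\neq F$ with $v(F')\leq v(F)$ in every coordinate. By Dickson's lemma there are only finitely many such $F$. By the same lemma, for a fixed $F$ the set $\{v(F')\mid F'\neq F\}$ has finitely many minimal elements. So on the segment $U_F$ is cut out by finitely many strict linear inequalities.
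\end{proof}

\begin{thm}[{\cite[Corollary 1.5]{Osi16}, \cite[Sections 6 and 8]{DGO17}}]\label{thm: ah}
Let $S$ be an acylindrically hyperbolic group. Then
\begin{enumerate}
\item every infinite normal subgroup of $S$ is acylindrically hyperbolic,
\item $S$ has an element of infinite order whose centralizer is virtually cyclic,
\item $S$ has a nontrivial normal subgroup which is free, and
\item every countable group embeds in a quotient of $S$.
\end{enumerate}
\end{thm}

\begin{lem}[cf. \cite{MO15}]\label{lem: wpd}
Let a group act on a simplicial tree. Assume that $g$ is hyperbolic and that its axis contains a segment $I$ with finite pointwise stabilizer. Then $g$ is WPD.
\end{lem}

\begin{proof}
Fix a vertex $x$ on the axis and $R>0$. For $M\gg0$, the segment $[x,g^Mx]$ contains a translate $I'=g^jI$ at distance more than $2R$ from both ends. An element which moves both ends by at most $R$ shifts $I'$ along the axis by at most $R$. Such elements lie in finitely many cosets of the pointwise stabilizer of $I'$, which is finite.
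\end{proof}

\section{A Noether--Fano inequality via resultants}
In this section $F$ is a fixed conic structure.

\begin{cons}[Energy]\label{cons: energy}
Let $h\in K\setminus F$ and $d:=d_F(h)$. Over a separable closure of $F$, choose a coordinate $t$ on $Q_F$ and write $h=f(t)/g(t)$ with $f$ and $g$ coprime. We regard $f$ and $g$ as binary forms of degree $d$ and put
$$\theta_h:=\frac{\Res(f,g)}{g(t)^{2d}}\,(dt)^{\otimes d^2}.$$
A common rescaling of $f$ and $g$ does not change $\theta_h$. A substitution $t=(\alpha u+\beta)/(\gamma u+\delta)$ of determinant $\Delta$ multiplies $f$ and $g$ by $(\gamma u+\delta)^d$ and the resultant by $\Delta^{d^2}$, while $dt=\Delta(\gamma u+\delta)^{-2}du$. So it does not change $\theta_h$ either. By Galois descent, $\theta_h\in\Omega_{K/F}^{\otimes d^2}$.

Choose $0\neq\omega\in\Omega^{n-1}_{F/k}$ and put $\Theta_h:=\omega^{\otimes d^2}\otimes\theta_h\in(\Omega^n_{K/k})^{\otimes d^2}$. For a divisorial valuation $w$ of $K$ with $w|_F=rE$ nontrivial, the \emph{energy} of $h$ at $w$ is
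$$\ee_w(h):=\frac1d\ord_w\Theta_h+2\max\{0,-w(h)\}-dr\ord_E\omega.$$
It does not depend on $\omega$. For $h\in F^\times$ we put $\ee_w(h):=0$.
\end{cons}

\begin{prop}\label{prop: local}
Assume that
\begin{itemize}
\item $w$ is a divisorial valuation of $K$ with $w|_F=rE$ nontrivial, and
\item $h\in K^\times$ and $d=d_F(h)$.
\end{itemize}
Then
\begin{enumerate}
\item $\ee_w(h)\geq0$,
\item if $E$ is split and $w$ is not a vertex, then $\ee_w(h)\geq rd/4$, and
\item if $E$ is split and $w\neq w'$ are vertices over $E$, then $\ee_w(h)+\ee_{w'}(h)\geq d/2$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $d>0$.\vspace{2mm}

\noindent\textbf{Step 1}. We reduce to the case $Q_F\cong\Pp^1_F$.

Suppose that $Q_F(F)=\emptyset$. A general line meets $Q_F$ in a point whose field $L$ is separable and quadratic over $F$. If $E$ is split, we choose instead a field $L\subset\widehat F$ as in the definition. Let $\widetilde w$ be a divisorial valuation of $KL$ with $\widetilde w|_K=\iota w$. In the split case we choose it over the valuation of $L$ induced by $\widehat F$.

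The integral closures of $\Oo_E$ in $L$ and of $\Oo_w$ in $KL$ are free of rank two. So they have the form $\Oo_E[\alpha]$ and $\Oo_w[\beta]$, and the Jacobians of the two extensions are $\alpha-\bar\alpha$ and $\beta-\bar\beta$. Computing the energy for the conic structure $L\subset KL$, we obtain
$$\ee_{\widetilde w}(h)=\iota\,\ee_w(h)+d\bigl(\widetilde w(\beta-\bar\beta)-\widetilde w(\alpha-\bar\alpha)\bigr).$$
Since $\alpha\in\Oo_w[\beta]$, the element $\beta-\bar\beta$ divides $\alpha-\bar\alpha$. Hence $\iota\,\ee_w(h)\geq\ee_{\widetilde w}(h)$, which reduces (1). If $E$ is split, then $\alpha-\bar\alpha$ is a unit and both extensions are \'etale. Then the energy and $r$ are unchanged, which reduces (2) and (3).\vspace{2mm}

\noindent\textbf{Step 2}. We compute the energy.

Now $K=F(t)$. Replacing $t$ by $1/t$ does not change its Gauss valuation $w_0$, so we may assume that $w(t)\geq0$. We scale $f$ and $g$ so that their coefficients lie in $\Oo_E$ and one of them is a unit. We choose $\omega$ with $\ord_E\omega=0$, and we put $R:=E(\Res(f,g))$. Then
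\begin{equation}\label{eq: energy}
\ee_w(h)=d\ord_w(\omega\otimes dt)-2\min\{w(f),w(g)\}+\frac{rR}{d}.
\end{equation}
In particular,
\begin{equation}\label{eq: gauss}
\ee_{w_0}(h)=R/d\geq0.
\end{equation}

Suppose that $w\neq w_0$. Then the center of $w$ on $\Pp^1_{\Oo_E}$ is a closed point. We apply Lemma \ref{lem: blowups} to its local ring and to $\bb=(f,g)$. Let $\delta_i$ be the degree of $R_i/\mm_i$ over the residue field of $E$.

The subscheme $\{f=g=0\}\subset\Pp^1_{\Oo_E}$ has finite length. By the Koszul complex, its ring of functions is isomorphic as an $\Oo_E$-module to the cokernel of the Sylvester matrix, which has length $R$. Thus $R\geq\sum\delta_im_i^2$. By \eqref{eq: energy} and completing squares,
\begin{equation}\label{eq: squares}
\ee_w(h)=\sum_i(dp_i-2p_im_i)+\frac{rR}{d}\ \geq\ d\sum_ip_i\Bigl(1-\frac{p_i}{r\delta_i}\Bigr).
\end{equation}
Since $p_i\leq p_1\leq w(\pi)=r$, every term on the right is nonnegative. This proves (1).\vspace{2mm}

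\noindent\textbf{Step 3}. We prove (2). There are three cases.

\textbf{Case 1}. $r\geq2$. Put $p_0:=r$, and let $j$ be the least index with $p_j\leq r/2$. It exists because $p_l=1$. The number $p_{j-1}$ is the value of $w$ on a regular parameter of $R_j$: we take $\pi$ if $j=1$, and a generator of $\mm_{j-1}R_j$ otherwise. By Lemma \ref{lem: blowups}(2),
$$\sum_{i\geq j}p_i\geq p_{j-1}>r/2.$$
For $i\geq j$ the bracket in \eqref{eq: squares} is at least $1/2$. Hence $\ee_w(h)\geq rd/4$.

\textbf{Case 2}. $r=1$ and $\delta_i\geq2$ for some $i$. Then $p_i=1$, and \eqref{eq: squares} gives $\ee_w(h)\geq d/2$.

\textbf{Case 3}. $r=1$ and $\delta_i=1$ for all $i$. Since $w(\pi)=1$, the element $\pi$ generates each $\mm_iR_{i+1}$. By induction on $i$, the ideal $\mm_i$ is generated by $\pi$ and $(t-a_i)/\pi^{i-1}$ for some $a_i\in\Oo_E$. So $w$ is the Gauss valuation of $(t-a_l)/\pi^l$, and it is a vertex.\vspace{2mm}

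\noindent\textbf{Step 4}. We prove (3). Choose $t$ so that $w'=w_0$. For $w$ we have $r=p_i=1$ and $l\geq1$. By \eqref{eq: gauss} and the equality in \eqref{eq: squares},
$$\ee_w(h)+\ee_{w'}(h)\geq\sum_{i=1}^l\Bigl(d-2m_i+\frac{2m_i^2}{d}\Bigr)\geq\frac{ld}{2}.\qedhere$$
\end{proof}

\begin{prop}\label{prop: global}
Let $F'$ be a conic structure, $H$ a polarization, and $\eta$ a nonzero element of $(\Omega^{n-1}_{F/k})^{\otimes N}$. Then
$$2\bigl(d_{F'}(H)-d_F(H)\bigr)\geq\sum_w\deg w\cdot\Bigl(\ee_w(H)+\frac{d_F(H)}{N}\,r_w\ord_{E_w}\eta\Bigr),$$
where $w$ runs over the places of $K/F'$ for which $w|_F=r_wE_w$ is nontrivial.
\end{prop}

\begin{proof}
By linearity it suffices to treat a single function $h$ in place of $H$. If $h\in F$, then the right side is zero and the left side is nonnegative. So assume that $d=d_F(h)>0$. Principal divisors on $Q_{F'}$ have degree zero, so we may take $\eta=\omega^{\otimes N}$. For a place $w$ of $K/F'$, put
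$$b_w:=\frac1d\ord_w\Theta_h+2\max\{0,-w(h)\}.$$
By \eqref{eq: degree}, we have $\sum_w\deg w\cdot b_w=-2d+2d_{F'}(h)$.

If $w|_F$ is nontrivial, then $b_w=\ee_w(h)+dr_w\ord_{E_w}\omega$ by definition. Otherwise $w$ is also a place of $K/F$, and we claim that $b_w=0$. This can be checked after a finite separable extension of $F$, which is \'etale at $w$. We may then choose $t$ with $w(t)\geq0$. In this case $\ord_w(\omega\otimes dt)=0$ and $\min\{w(f),w(g)\}=0$. Hence $\ord_w\Theta_h=-2d\,w(g)=-2d\max\{0,-w(h)\}$, as claimed.
\end{proof}

\begin{defn}[Heavy valuations]\label{defn: heavy}
Fix an integer $N\geq4$. For a divisorial valuation $\Gamma$ of $F$, let $W(\Gamma)$ be the $k$-vector space of all $\eta\in(\Omega^{n-1}_{F/k})^{\otimes N}$ such that $\ord_\Gamma\eta\geq-1$, and $\ord_E\eta\geq0$ for every divisorial valuation $E\neq\Gamma$ of $F$. We say that $\Gamma$ is \emph{heavy} if
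\begin{itemize}
\item $\Gamma$ is split,
\item some element of $W(\Gamma)$ has a pole along $\Gamma$, and
\item the ratios of the nonzero elements of $W(\Gamma)$ generate $F$ over $k$.
\end{itemize}
A polarization $H$ is \emph{balanced} at a heavy valuation $\Gamma$ if $\ee_w(H)\geq d_F(H)/4$ for every vertex $w$ over $\Gamma$.

If $H$ is not balanced at $\Gamma$, then by Proposition \ref{prop: local}(3) exactly one vertex $w$ over $\Gamma$ satisfies $\ee_w(H)<d_F(H)/4$. We call it the \emph{position} of $H$ over $\Gamma$.
\end{defn}

\begin{thm}[Noether--Fano inequality]\label{thm: nf}
If $H$ is balanced at a heavy valuation $\Gamma$ of $F$, then $H\in U_F$.
\end{thm}

\begin{proof}
Let $F'\neq F$ be a conic structure. We use the notation of Proposition \ref{prop: global}. Put $\gamma_w:=1$ if $E_w=\Gamma$, and $\gamma_w:=0$ otherwise. By the hypothesis and Proposition \ref{prop: local}(1)(2),
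$$\ee_w(H)\geq\frac{\gamma_wr_wd_F(H)}{4}\geq\frac{\gamma_wr_wd_F(H)}{N}.$$
For $0\neq\eta\in W(\Gamma)$, the divisor
$$D_\eta:=\sum_wr_w(\ord_{E_w}\eta+\gamma_w)\,[w]$$
on $Q_{F'}$ is effective. Proposition \ref{prop: global} gives
$$2\bigl(d_{F'}(H)-d_F(H)\bigr)\geq\frac{d_F(H)}{N}\deg D_\eta.$$
Since $F\not\subset F'$, there are $\eta,\eta'\in W(\Gamma)$ with $\eta/\eta'\notin F'$. The divisor of this function on $Q_{F'}$ is $D_\eta-D_{\eta'}$, and the function has a zero. Thus $\deg D_\eta>0$, and so $d_{F'}(H)>d_F(H)$.
\end{proof}

\section{Heavy valuations}
We keep the conic structure $F$ and the integer $N\geq4$.

\begin{lem}\label{lem: heavy}
The following hold.
\begin{enumerate}
\item On any normal model of $F$, all but finitely many heavy valuations are given by prime divisors.
\item If $\Gamma$ is heavy, then $\dim_kW(\Gamma)<\infty$, and the stabilizer of $\Gamma$ in $\Aut(F/k)$ is finite.
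\end{enumerate}
\end{lem}

\begin{proof}
(1) A dense open subset misses only finitely many prime divisors, so it suffices to treat a normal projective model $B$. For each heavy $\Gamma$ which is not a divisor on $B$, choose $\eta_\Gamma\in W(\Gamma)$ with a pole along $\Gamma$. It has no other pole. Hence these forms are linearly independent, and they lie in the finite dimensional space $H^0(B,NK_B)$.

(2) If $\Gamma$ is a divisor on a normal projective model $B$, then $W(\Gamma)\subset H^0(B,NK_B+\Gamma)$. This gives the first assertion.

The stabilizer $S$ of $\Gamma$ acts linearly on $W(\Gamma)$. So it acts by projective transformations on the variety $B'\subset\Pp(W(\Gamma)^\vee)$ defined by this linear system, and $k(B')=F$. Suppose that $S$ is infinite. Then its Zariski closure contains a subgroup $T$ isomorphic to $\mathbb G_a$ or $\mathbb G_m$, which acts nontrivially on $B'$.

By Rosenlicht's theorems on rational quotients and cross sections \cite{Ros56}, a smooth $T$-invariant dense open subset $V\subset B'$ has a quotient whose generic fiber is a homogeneous curve isomorphic to $\mathbb A^1$ or $\mathbb A^1\setminus\{0\}$ over $F_0:=F^T$. Take $0\neq\eta\in W(\Gamma)$ and apply \eqref{eq: degree} to the extension $F/F_0$. We find that $\Gamma$ is a place of $F/F_0$ of degree at least $2N$. It is therefore neither $0$ nor $\infty$, so it is a closed point of the generic fiber. Thus $\Gamma$ is a prime divisor on $V$ which is not $T$-invariant. On the other hand, the center of $\Gamma$ on $B'$ is invariant under $S$, and hence under the closure of $S$. This is a contradiction.
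\end{proof}

\begin{cons}[Parity]\label{cons: parity}
Extend $Q_F$ to a smooth conic bundle $X^\circ\to B^\circ$ over a smooth model $B^\circ$ of $F$, which need not be proper. If a heavy valuation $\Gamma$ is a divisor on $B^\circ$, then its preimage in $X^\circ$ is a vertex over $\Gamma$. We call this vertex \emph{standard}.

Let $\Lambda_F$ be the set of families $x=(x_\Gamma)$ of vertices, one over each heavy $\Gamma$, such that $x_\Gamma$ is standard for all but finitely many $\Gamma$. Two choices of $X^\circ\to B^\circ$ agree over a dense open subset. So by Lemma \ref{lem: heavy}(1), the set $\Lambda_F$ is nonempty and independent of the choice. In particular, $J_F$ acts on it.

Let $A_F$ be the $\Zz/2$-vector space whose basis is the set of $J_F$-orbits $[\Gamma]$ of heavy valuations. For $x,x'\in\Lambda_F$ we put
$$\chi_F(x,x'):=\sum_\Gamma\operatorname{dist}(x_\Gamma,x'_\Gamma)\,[\Gamma]\in A_F.$$
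This function is $J_F$-invariant. Since trees are bipartite, it satisfies $\chi_F(x,x')+\chi_F(x',x'')=\chi_F(x,x'')$. Therefore
$$\chi_F:J_F\longrightarrow A_F,\qquad g\longmapsto\chi_F(x,gx),$$
is a homomorphism which does not depend on $x$.
\end{cons}

\begin{prop}\label{prop: existence}
For every conic structure $F$, the integer $N\geq4$ can be chosen so that $\chi_F(J_F)$ is infinite.
\end{prop}

\begin{proof}
Put $m:=n-1\geq2$. There are a separable quadratic extension $L/F$ and an element $c\in F^\times$ such that $Q_F$ has the equation
$$U\bar U=cY^2,\qquad U\in L,\ Y\in F.$$
Indeed, if $Q_F$ has a rational point, then we take any $L$ and $c=1$. Otherwise we take the field of a general line section, and split off the corresponding binary form. Each $z\in L^\times$ defines an element $g_z\in J_F$ by $U\mapsto(z/\bar z)U$. Over $L$ it multiplies the coordinate $t=U/Y$ by $z/\bar z$.

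Choose a separating transcendence basis $x=(x_1,\dots,x_m)$ of $F$. Let $\rho:B\to\Pp^m$ and $\widetilde B\to\Pp^m$ be the normalizations of $\Pp^m$ in $F$ and in $L$. Let $\vartheta$ be a primitive element of $L/k(x)$ which is integral over $k[x]$, and let
$$P(x,T)=T^D+c_1(x)T^{D-1}+\dots+c_D(x)$$
be its minimal polynomial. Fix an integer $b$ with $\deg c_i\leq ib$ for all $i$.

Fix a dense open subset $B^\circ\subset\rho^{-1}(\mathbb A^m)$ over which $\rho$ and $\widetilde B\to B$ are \'etale, and $c$ and $\vartheta-\bar\vartheta$ are units. Over $B^\circ$ the equation above defines a smooth conic bundle $X^\circ$. We put
$$N:=Dm\geq4.$$
Let $e\gg0$, let $a\in k[x]$ be a general polynomial of degree $e$, and put $z:=a-\vartheta$.\vspace{2mm}

\noindent\textbf{Step 1}. Let $Z\subset\Pp^m$ be the hypersurface of degree $De$ defined by $P(x,a(x))$. We show that $Z$ has multiplicity at most $N$ at every point.

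Since $e>b$, the restriction of $Z$ to the hyperplane at infinity is $D$ times the smooth hypersurface defined by the leading form of $a$. So the multiplicity at a point at infinity is at most $D$.

Now let $q\in\mathbb A^m$ be a closed point, and restrict to the line $q+(\tau,0,\dots,0)$. On this line $P=\prod_{j=1}^D(T-\vartheta_j)$, with roots $\vartheta_j$ in an algebraic closure of $k((\tau))$. If $Z$ has multiplicity greater than $Dm$ at $q$, then $\ord_\tau(a-\vartheta_j)>m$ for some $j$. This leaves at most $D$ possibilities for the restriction of $a$ modulo $\tau^{m+1}$, which is a condition of codimension $m+1$ on $a$. The point $q$ moves in dimension $m$, so a general $a$ satisfies this condition at no point.\vspace{2mm}

\noindent\textbf{Step 2}. We construct a split valuation $\Gamma$.

By the choice of $b$, the function $z$ extends to a section $s$ of the pullback of $\Oo(e)$ to $\widetilde B$. This section does not vanish on any divisor at infinity. On the affine part of $\widetilde B$, the function $z$ is, up to a scalar, a general member of the system spanned by $\vartheta$ and the polynomials of degree at most $e$. That system defines a finite and generically unramified morphism, and $m\geq2$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou83}, the divisor of $s$ is a reduced prime divisor $\widetilde\Gamma$ which meets the preimage of $B^\circ$.

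Since $z-\bar z=\bar\vartheta-\vartheta$, the function $\bar z$ does not vanish on $\widetilde\Gamma$. So the image $\Gamma\subset B$ of $\widetilde\Gamma$ has two preimages, and $L$ embeds in the completion of $F$ at $\Gamma$. Thus $\Gamma$ is split. Moreover, $\Gamma$ is the divisor of
$$\varphi:=s\bar s\in H^0(B,\rho^*\Oo(2e)),$$
and $\rho^*Z-\Gamma$ is an effective Cartier divisor.\vspace{2mm}

\noindent\textbf{Step 3}. We show that $\Gamma$ is heavy, and that $\dim W(\Gamma)\to\infty$ as $e\to\infty$.

Let $\omega_0$ be a nowhere vanishing section of $\Omega^m_{\Pp^m}(m+1)$. For $u\in H^0(B,\rho^*\Oo(2e-N(m+1)))$, put
$$\eta_u:=\frac{u\cdot\rho^*\omega_0^{\otimes N}}{\varphi}\in(\Omega^m_{F/k})^{\otimes N}.$$
By \eqref{eq: pullback}, this form is regular along every prime divisor of $B$ other than $\Gamma$. Along $\Gamma$ its order is at least $-1$, with equality if $u$ does not vanish on $\Gamma$.

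Let $E$ be a divisorial valuation of $F$ which is not a divisor on $B$, and write $E|_{k(x)}=rE_0$. Since $\rho$ is finite, the center of $E_0$ on $\Pp^m$ has codimension at least two. By Step 1 and Lemma \ref{lem: blowups}(1)(2),
$$E_0(Z)\leq N\sum p_i\leq N\ord_{E_0}\omega_0.$$
By \eqref{eq: pullback} it follows that $N\ord_E\rho^*\omega_0\geq E(\rho^*Z)\geq E(\Gamma)$. So $\ord_E\eta_u\geq0$, and $\eta_u\in W(\Gamma)$.

The integer $N$ does not depend on $e$, and $\rho^*\Oo(1)$ is ample. So for $e\gg0$ the sections $u$ form a very ample system whose dimension tends to infinity. This proves both assertions.\vspace{2mm}

\noindent\textbf{Step 4}. We compute the parity of $g_z$.

Only finitely many heavy valuations are not divisors on $B^\circ$. The dimension of $W$ is constant on orbits, so for $e\gg0$ none of these valuations lies in $[\Gamma]$. The map $g_z$ is an automorphism of $X^\circ$ over $B^\circ\setminus\Gamma$. It therefore fixes the standard vertex over every other heavy divisor of $B^\circ$. Since $z/\bar z$ has order one along $\widetilde\Gamma$, it moves the standard vertex over $\Gamma$ by distance one.

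Hence the coefficient of $[\Gamma]$ in $\chi_F(g_z)$ is $1$. By Step 3, infinitely many orbits $[\Gamma]$ arise in this way, and the proposition follows.
\end{proof}

\section{Proof of the main theorem}
In each $G$-orbit of conic structures we choose one member and an integer $N$ for it as in Proposition \ref{prop: existence}. We use this $N$ for the whole orbit. Then all the constructions of Sections 4 and 5 are $G$-equivariant.

\begin{lem}\label{lem: position}
Let $F$ be a conic structure, and let $Z_F$ be the set of polarizations which are balanced at some heavy valuation of $F$. For $H\notin Z_F$, let $p_F(H)$ be the family of positions of $H$. Then
\begin{enumerate}
\item $p_F(H)\in\Lambda_F$,
\item $p_F$ is constant on every segment which is disjoint from $Z_F$, and
\item $Z_F\subset U_F$. In particular, for $F'\neq F$ the map $p_F$ takes a single value $p_F(F')$ on $U_{F'}$.
\end{enumerate}
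\end{lem}

\begin{proof}
After shrinking $B^\circ$, every function which occurs in $H$ defines a morphism $X^\circ\to\Pp^1$. At a standard vertex all the resultants are then units, so $\ee_w(H)=0$ by \eqref{eq: gauss}. This proves (1).

For a fixed heavy $\Gamma$, the conditions $\ee_w<d_F/4$ define pairwise disjoint open subsets of a segment. If the segment is disjoint from $Z_F$, then these subsets cover it. This proves (2). Part (3) follows from Theorem \ref{thm: nf}, Lemma \ref{lem: regions} and (2).
\end{proof}

\begin{cons}\label{cons: tree}
Assume that $X$ has more than one conic structure. For $H\notin\bigcup_FZ_F$, put
$$y(H):=(p_F(H))_F\in\prod_F\Lambda_F,$$
and let $\mathcal Y$ be the set of these families. We define a bipartite graph $\Tt$ whose vertices are the conic structures and the elements of $\mathcal Y$. We join $F$ to $y=(y_{F'})_{F'}$ when
$$y_{F'}=p_{F'}(F)\qquad\text{for every }F'\neq F.$$
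The group $G$ acts on $\Tt$. Two distinct neighbors of $F$ differ exactly in their $F$-coordinate.
\end{cons}

\begin{proof}[Proof of Theorem \ref{thm: tree}]
We show that the graph $\Tt$ has the required properties.\vspace{2mm}

\noindent\textbf{Step 1}. $\Tt$ is connected.

We represent a vertex $y$ by a polarization $H$ with $y(H)=y$, and a vertex $F$ by any point of $U_F$. Consider the segment between representatives of two vertices. If it meets no $U_F$, then the two vertices coincide by Lemma \ref{lem: position}.

Otherwise, by Lemma \ref{lem: regions}, the segment meets finitely many sets $U_{F_1},\dots,U_{F_s}$ in disjoint relatively open intervals, which we list in order. Between any two consecutive intervals we choose a point which lies in no $U_F$, and we cut the segment at these points. The $i$-th piece meets $U_{F_i}$ and no other $U_{F'}$. So for $F'\neq F_i$, the map $p_{F'}$ is defined on this piece and has the constant value $p_{F'}(F_i)$. Hence each end of the piece represents either $F_i$ or a neighbor of $F_i$. This gives a path between the two vertices.\vspace{2mm}

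\noindent\textbf{Step 2}. $\Tt$ has no cycles.

Fix $F$. On the vertices other than $F$, define a map to $\Lambda_F$ by $y\mapsto y_F$ and $F'\mapsto p_F(F')$. By construction it is constant along every edge which does not contain $F$. It also takes different values at different neighbors of $F$. So no cycle passes through $F$. As $F$ is arbitrary, $\Tt$ is a tree, and (1) holds.\vspace{2mm}

\noindent\textbf{Step 3}. We prove (2).

Since there is more than one conic structure, some $y\in\mathcal Y$ has two neighbors $F_1\neq F_2$. By Proposition \ref{prop: existence} there are $g_i\in J_{F_i}$ with $\chi_{F_i}(g_i)\neq0$. Then $g_iy\neq y$, so
$$I:=(g_2^{-1}y,\ F_2,\ y,\ F_1,\ g_1y)$$
is a segment of length $4$. The element $g:=g_1g_2$ sends the first vertex of $I$ to the last one, and $gF_2=g_1F_2\neq F_1$. So the translates $g^jI$ form a line without backtracking. Thus $g$ is hyperbolic, and its axis contains $I$.

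Let $S$ be the pointwise stabilizer of $I$. It preserves $F_1$. It also preserves the set of heavy valuations of $F_1$ over which $y_{F_1}$ and $(g_1y)_{F_1}$ differ. This set is finite and nonempty. By Lemma \ref{lem: heavy}(2), the image of $S$ in $\Aut(F_1/k)$ is finite. The same holds for $F_2$. So a subgroup of finite index in $S$ is contained in $\Aut(K/F_1F_2)$. Since $F_1\neq F_2$, the extension $K/F_1F_2$ is finite. Hence $S$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
(1) The spaces $A_F$ for $F$ in a fixed orbit are canonically identified with each other. By Proposition \ref{prop: existence}, we may choose for each orbit a linear map $A_F\to A$ which is surjective on $\chi_F(J_F)$. Let $\bar\chi_F$ be the composition of $\chi_F$ with this map. We regard it as taking values in the factor $A_{[F]}$ of the free product which is indexed by the orbit of $F$.

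If $F$ is the only conic structure, then $G=J_F$, and $\bar\chi_F$ is the required homomorphism. Otherwise we use the tree $\Tt$. For a path $y=y_0,F_1,y_1,\dots,F_s,y_s=y'$ between two vertices in $\mathcal Y$, put
$$\kappa(y,y'):=\prod_{i=1}^s\bar\chi_{F_i}\bigl((y_{i-1})_{F_i},(y_i)_{F_i}\bigr).$$
By the additivity of $\chi_F$, the product does not change when a backtracking is removed. Since $\Tt$ is a tree, it depends only on $y$ and $y'$. It is $G$-invariant, and $\kappa(y,y')\kappa(y',y'')=\kappa(y,y'')$. So for a fixed $o\in\mathcal Y$, the map
$$\psi(g):=\kappa(o,go)$$
is a homomorphism from $G$ to the free product. It remains to show that $\psi$ is surjective.

Suppose that $y\in\mathcal Y$ satisfies $\kappa(o,y)\in\psi(G)$, and let $F$ be a neighbor of $y$. For $j\in J_F$ we have
$$\psi(j)=\kappa(o,y)\,\bar\chi_F(j)\,\kappa(o,y)^{-1}.$$
Hence $A_{[F]}\subset\psi(G)$. It follows that $\kappa(o,y')\in\psi(G)$ for every neighbor $y'$ of $F$. By induction on the distance from $o$, the image of $\psi$ contains every factor. This proves (1).

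(2) By (1), the group $G$ is not virtually cyclic. If $X$ has more than one conic structure, then $G$ is acylindrically hyperbolic by Theorem \ref{thm: tree} and Lemma \ref{lem: wpd}.

Conversely, assume that $F$ is the only conic structure, and suppose that $G$ is acylindrically hyperbolic. Let $\mathcal D$ be the quaternion algebra of $Q_F$. Then $\Aut(K/F)\cong\mathcal D^\times/F^\times$ is an infinite normal subgroup of $G$. By Theorem \ref{thm: ah}(1)(2), it has an element of infinite order whose centralizer in $\mathcal D^\times/F^\times$ is virtually cyclic. Let $a\in\mathcal D^\times$ represent this element. The centralizer contains $F[a]^\times/F^\times$, so this group is finitely generated.

The algebra $F[a]$ has dimension two. It is not an inseparable field extension, since then $a^2\in F$. If it is $F\times F$ or the algebra of dual numbers, then $F[a]^\times/F^\times$ is $F^\times$ or $(F,+)$, and neither is finitely generated. So $F[a]$ is a separable quadratic extension $L$ of $F$. Step 2 of the proof of Proposition \ref{prop: existence}, applied to $L$, gives infinitely many prime divisors $\widetilde\Gamma$ on $\widetilde B$ for which the homomorphism $z\mapsto\ord_{\widetilde\Gamma}(z/\bar z)$ is nonzero on $L^\times/F^\times$. On any given element, only finitely many of these homomorphisms are nonzero. So $L^\times/F^\times$ is not finitely generated either, a contradiction.
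\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
The first assertion follows from Theorem \ref{thm: main}(2) and Theorem \ref{thm: ah}(4). By Theorem \ref{thm: ah}(1), an infinite subnormal subgroup of $G$ is acylindrically hyperbolic. By Theorem \ref{thm: ah}(3) it has a nontrivial free normal subgroup, so it is not simple.
\end{proof}

\end{document}
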